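\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\car}{\curvearrowright}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tp}{\operatorname{tp}}

\title[Complexity and index results for measure equivalence]{Some complexity and index results for measure equivalence of wreath product groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that measure equivalence of finitely generated groups is a complete analytic equivalence relation. In particular it is not Borel, and it cannot be classified by the orbits of a Polish group action. We also show that the sets of indices of ergodic self-couplings of countable groups are exactly the analytic subgroups of $\R_+^*$, which answers a question of Gaboriau. Both results come from a deformation/rigidity theorem for arbitrary couplings between certain iterated wreath products.
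\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and Notations}

In this paper we use the rigidity of wreath products to determine how hard it is to classify groups up to measure equivalence, and with which indices a group can be measure equivalent to itself.

Following Gromov \cite{Gr93}, a \emph{coupling} of two countable groups $G,G'$ is a nonzero standard $\sigma$-finite measure space $(\Om,m)$ with a measure preserving action of $G\times G'$ for which both groups have fundamental domains of finite measure. The ratio $m(\Om/G')/m(\Om/G)$ of these measures is its \emph{index}. The groups are \emph{measure equivalent}, $G\cong_{ME}G'$, if they have a coupling. Ergodic couplings of index $t$ correspond to stable orbit equivalences, with constant $t$, between free ergodic probability measure preserving (p.m.p.) actions \cite{Fu99b,Ga05}. We write $G\cong_{OE}G'$ when there is an ergodic coupling of index one.

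Many families of groups have been classified up to measure equivalence. The infinite amenable groups form one class \cite{OW80}, higher rank lattices and mapping class groups are rigid \cite{Fu99a,Ki10}, and the classification of Baumslag--Solitar groups was recently completed \cite{GPTTW}. There are continuum many classes, as one can see from \cite{Ga02} or \cite{MS06}. The difficulty of the full classification problem is measured by Borel reducibility: a relation $\mathcal E$ \emph{reduces} to $\mathcal E'$ if there is a Borel map $f$ with $x\,\mathcal E\,y\Leftrightarrow f(x)\,\mathcal E'f(y)$. On the space of finitely generated groups, isomorphism is a universal countable Borel relation \cite{TV99}, virtual isomorphism is a universal $K_\sigma$ relation, and quasi-isometry is $K_\sigma$ \cite{Th08}. Measure equivalence is analytic by its definition. To our knowledge it was not known whether it is Borel.

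An analytic equivalence relation is \emph{complete} if all others reduce to it \cite{LR05}. Examples are isomorphism of separable Banach spaces \cite{FLR09} and bi-embeddability of countable groups \cite{Wi14}. Our first result adds measure equivalence to this list, already for finitely generated groups.

\begin{thm}\label{mainA}
There is an integer $d$ with the following property. For every analytic equivalence relation $\mathcal E$ on a standard Borel space there is a Borel map $x\mapsto G_x$ into the space of marked groups on $d$ generators, with torsion-free values, such that
\[
x\,\mathcal E\,y\iff G_x\cong_{ME}G_y\iff G_x\cong_{OE}G_y .
\]
Thus measure equivalence and orbit equivalence of finitely generated groups are complete analytic equivalence relations.
\end{thm}

The second result concerns the set $I_{ME}(G)\subset\R_+^*$ of indices of ergodic couplings of $G$ with itself (see \cite{Ga05}, and \cite{IPR} for a von Neumann algebraic analogue). This set equals $\{1\}$ if $G$ has a finite nonzero $\ell^2$-Betti number \cite{Ga02}, and it equals $\R_+^*$ if $G$ is infinite amenable. Gaboriau asked whether it can be discrete and different from $\{1\}$ \cite[Section 2]{Ga05}. We find all its possible values.

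\begin{thm}\label{mainB}
A subset of $\R_+^*$ is of the form $I_{ME}(G)$, for a countable group $G$, if and only if it is an analytic subgroup.
\end{thm}

So $I_{ME}(G)$ can be $t^{\Z}$ for any $t>0$, and it can fail to be Borel. By contrast, the fundamental group of a single II$_1$ equivalence relation is always Borel and Polishable \cite{PV10}.

The idea behind both theorems is taken from the work of Chifan, Popa and Sizemore \cite{CPS}, which builds on \cite{Po06,Io07}. The lamps of a wreath product carry a deformation that is present in every action. It forces a property (T) subgroup into the acting group or into finitely many lamps, and malnormality then makes this position unique. In this way \cite{CPS} recovers the measure equivalence class of the acting group; see also \cite{Sa09,Dr22,TW24} for couplings of wreath products.

We apply this idea to wreath products in which malnormality fails in a prescribed pattern. The intersections between conjugates of the rigid subgroups encode an arbitrary countable structure, and every coupling has to respect it (Theorem \ref{rigidity}). Structures have been encoded in generalized Bernoulli actions before, in order to compute the symmetries of one given factor \cite{PV08,De15}. Mapping a coupling equivariantly to a space of isomorphisms is the strategy of \cite{Fu99a,Ki10}.

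This turns measure equivalence into the problem of solving linear equations in an integer valued function over some p.m.p.\ action. No integrability is required of the function. Using heavy tails, we show that the right-hand sides for which a solution exists can form any analytic subgroup of $\Z^\N$ (Theorem \ref{linear}).

\vskip 0.05in
\noindent{\bf Organization of the paper.} Section \ref{sec:def} presents the deformation in the language of cocycles, and Section \ref{sec:int} contains the intertwining tools. In Sections \ref{sec:rigid} and \ref{sec:ME} we construct the groups and describe their couplings. Section \ref{sec:lin} treats the linear equations. Theorems \ref{mainA} and \ref{mainB} are proved in Sections \ref{sec:complexity} and \ref{sec:index}.

\vskip 0.05in
\noindent{\bf Notations.} Acting groups are countable, maps are measurable, and null sets are ignored. We write $H^{(J)}=\bigoplus_JH$ and, if $\Delta$ acts on $J$, $H\wr_J\Delta=H^{(J)}\rtimes\Delta$. For a finite set $F\subset J$ we view $H^F$ as a subgroup of $H^{(J)}$. If $L$ is a subgroup of one of the two groups of a coupling and $Z$ is an $L$-invariant set, then $m(Z/L)$ is the measure of a fundamental domain for $L\car Z$.

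Suppose that $G$ and $G'$ act by automorphisms on countable groups, graphs or relational structures $\bA$ and $\bA'$. Then $G\times G'$ acts on the standard Borel space $\Iso(\bA,\bA')$ of isomorphisms by $(g,g')\phi=g'\phi g^{-1}$.

We denote by $\mathcal C$ the class of groups having a finite subnormal series whose quotients are free or torsion-free abelian. The letters $Q$ and $\Sigma$ stand for two copies of a fixed infinite torsion-free group with property (T), for instance the level $3$ congruence subgroup of $SL(3,\Z)$. Finally, $\F$ is the free group on two generators.

\section{Deformations of wreath products and cocycles}\label{sec:def}

A wreath product $H\wr_J\Delta$ permutes $J\times H$ by $h\delta\cdot(j,x)=(\delta j,h_{\delta j}x)$. It therefore acts isometrically on the affine Hilbert space
\begin{equation}\label{affine}
\xi_0+\ell^2_\R(J\times H),\qquad \xi_0=1_{J\times\{1\}} .
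\end{equation}
For $g=h\delta$ we have $\|g\xi_0-\xi_0\|^2=2|\operatorname{supp}h|$. Up to a change of parameter, the functions $\exp(-t\|g\xi_0-\xi_0\|^2)$ are the multipliers obtained by compressing the malleable deformation of \cite[Section 1]{CPS}. See also \cite{CMV04} for wall structures on wreath products.

Let $T\car(X,\mu)$ be a p.m.p.\ action and $c:T\times X\to L$ a cocycle. A map $f$ from $X$ to an $L$-space is \emph{equivariant} if $f(gx)=c(g,x)f(x)$. We say that $c$ \emph{reduces} to a family of subgroups of $L$ if $X$ has a countable partition into invariant sets, on each of which $c$ is cohomologous to a cocycle with values in a member of the family. Equivalently, there is an equivariant map into a countable $L$-set whose stabilizers are conjugate to members of the family. Reductions can be iterated. If the image of $c$ in $L/N$ reduces to $\{1\}$, then $c$ reduces to $N$.

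Parts (2) and (3) below are cocycle versions of Theorems 3.6 and 3.5 in \cite{CPS}. We need (2) without any condition on the stabilizers. Part (1) is well known, see \cite{Zi84,AS90}.

\begin{thm}\label{locate}
Let $T$ have property {\rm(T)} and let $c:T\times X\to L$ be a cocycle over a p.m.p.\ action.
\begin{enumerate}
\item If $L\in\mathcal C$, then $c$ reduces to $\{1\}$.
\item If $L=\Z\wr_J\Delta$, then $c$ reduces to $\Delta$.
\item If $L=H\wr_J\Delta$, where $\Delta$ is torsion-free and acts freely on $J$, then $c$ reduces to the family formed by $\Delta$ and the groups $H^F$, with $F\subset J$ finite.
\end{enumerate}
\end{thm}

The proof uses the following known fixed point property (cf.\ \cite{AD05}).

\begin{lem}\label{FH}
Let $T$ and $c$ be as above. If $L$ acts isometrically on a separable real Hilbert space $\mathcal H$, then there is an equivariant map $X\to\mathcal H$.
\end{lem}

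\begin{proof}
For $t>0$ let $\mathcal H_t$ be the Hilbert space spanned by unit vectors $v_t(\xi)$, $\xi\in\mathcal H$, with $\langle v_t(\xi),v_t(\eta)\rangle=\exp(-t\|\xi-\eta\|^2)$. The group $L$ acts on $\mathcal H_t$, and so $T$ acts on $L^2(X,\mathcal H_t)$ by $(g\zeta)(gx)=c(g,x)\zeta(x)$. The coefficient of the constant function $v_t(0)$ at $g$ is $\int\exp(-t\|c(g,x)0\|^2)\,d\mu(x)$, which tends to $1$ as $t\to0$. By property (T) there is a nonzero invariant vector $\zeta$ for some $t$.

If $\zeta(x)\neq0$, the continuous function $u_x(\xi)=|\langle\zeta(x),v_t(\xi)\rangle|$ is nonzero, and it tends to $0$ as $\|\xi\|\to\infty$. Let $f(x)$ be the circumcenter of the nonempty bounded open set $\{u_x>\frac12\sup u_x\}$. It can be computed from a countable dense subset of $\mathcal H$, so $f$ is measurable. It is equivariant on the invariant set $\{\zeta\ne0\}$. An exhaustion argument finishes the proof.
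\end{proof}

\begin{proof}[Proof of Theorem \ref{locate}]
In each case we compose the map of Lemma \ref{FH} with an $L$-equivariant Borel map from $\mathcal H$ to a countable set.

(1) We may assume that $L$ is free or torsion-free abelian. Then $L$ has a metrically proper action on some $\mathcal H$. This action is free, with closed discrete orbits, so there is an equivariant Borel map $\mathcal H\to L$.

(2) Let $\Z^{(J)}$ act on $\ell^2_\R(J)$ by translations and $\Delta$ by permutations. The rounding map $\xi\mapsto(\lfloor\xi_j+\frac12\rfloor)_j$ is equivariant and takes values in $\Z^{(J)}=L/\Delta$.

(3) For $\xi$ in the space \eqref{affine}, let $F$ be the set of $j\in J$ for which the number of $x\in H$ with $\xi(j,x)>\frac12$ is not one. This set is finite. For $j\notin F$ the unique such $x$ is equal to $1$ with finitely many exceptions, so these elements define a point of $H^{(J)}/H^F$. We get an equivariant map into $\bigsqcup_FH^{(J)}/H^F$. The stabilizers are conjugate to the groups $H^F\rtimes\operatorname{Stab}_\Delta(F)$. Such a group is $\Delta$ if $F=\emptyset$, and is $H^F$ otherwise.
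\end{proof}

\section{Intertwining techniques for couplings}\label{sec:int}

We use a pointwise form of Sako's local embeddings \cite{Sa09}, which are the counterpart for couplings of Popa's intertwining \cite{Po06}. Let $\Om$ be a coupling of $G$ and $G'$, and let $L<G$, $L'<G'$. An \emph{$(L,L')$-set} is an $L\times L'$-invariant set $Z\subset\Om$ for which the function
\[
n_Z=\sum_{g'L'\in G'/L'}1_{g'Z}
\]
is bounded. The number $n_Z(\om)$ counts the $L'$-orbits in $Z\cap G'\om$, so $m(Z/L')=\int_{\Om/G'}n_Z\,dm<\infty$. We write $L\prec_\om L'$ if $\om$ lies in the essential union of all $(L,L')$-sets. The relation $L'\prec_\om L$ is defined by exchanging the roles of $G$ and $G'$.

If $X$ is a fundamental domain for $G'$, then $G$ acts on $X\cong\Om/G'$ by $g\cdot x=(g,c(g,x))x$, for a unique cocycle $c:G\times X\to G'$.

\begin{lem}\label{calculus}
Let $L,L_1<G$ and $L',L_1'<G'$. The following hold for almost every $\om$, as do the statements with $G$ and $G'$ exchanged.
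\begin{enumerate}
\item If $L_1\subset L\prec_\om L'\subset L_1'$, then $L_1\prec_\om L_1'$.
\item If $L\prec_\om L'$, then $gLg^{-1}\prec_{(g,g')\om}g'L'g'^{-1}$.
\item If $L\prec_\om L'$ and $L\prec_\om L_1'$, then $L\prec_\om L'\cap L_1'$.
\item If $L\prec_\om L'\prec_\om L_1$, then $[L:L\cap L_1]<\infty$. In particular, $L\prec_\om\{1\}$ only if $L$ is finite.
\item If $c_{|L}$ reduces to a countable conjugation invariant family of subgroups, then $L\prec_\om T'$ for some member $T'$ of the family.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2), replace $Z$ by $L_1'Z$ and by $(g,g')Z$. For (3), note that $G'/(L'\cap L_1')$ embeds in $G'/L'\times G'/L_1'$, so that $n_{Z\cap Z_1}\le n_Zn_{Z_1}$.

For (4), let $Z$ be an $(L,L')$-set and $Z_1$ an $(L',L_1)$-set with $m(Z\cap Z_1)>0$. For $g\in L$ we have $Z\cap gZ_1=g(Z\cap Z_1)$. Summing over $g\in L/(L\cap L_1)$ gives
\[
[L:L\cap L_1]\;m\big((Z\cap Z_1)/L'\big)\le\|n_{Z_1}\|_\infty\,m(Z/L')<\infty .
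\]
The last assertion of (4) is the case $L'=L_1=\{1\}$.

For (5), let $f:X\to J$ be an $L$-equivariant map into a countable $G'$-set with stabilizers in the family. The formula $f(g'x)=g'f(x)$ extends it to an $L$-invariant, $G'$-equivariant map on $\Om$. Each $Z=f^{-1}(j)$ is then an $(L,\operatorname{Stab}j)$-set with $n_Z\le1$.
\end{proof}

Couplings will be produced with the next lemma.

\begin{lem}\label{extend}
Let $G=K\rtimes\Delta$ and $G'=K'\rtimes\Delta'$. Let $\Om_0$ be an ergodic coupling of $\Delta$ and $\Delta'$ with an equivariant map $\theta:\Om_0\to\Iso(K,K')$. Then $\Om=K'\times\Om_0$ is an ergodic coupling of $G$ and $G'$ with the same index.

Assume also that $G,G'$ act on $\bA,\bA'$, and that $\kappa:\Om_0\to\Iso(\bA,\bA')$ is a $\Delta\times\Delta'$-equivariant map with $\kappa_\om h=\theta_\om(h)\kappa_\om$ for $h\in K$. Then $(y,\om)\mapsto y\kappa_\om$ is $G\times G'$-equivariant on $\Om$.
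\end{lem}

\begin{proof}
For $h\in K$, $\delta\in\Delta$, $h'\in K'$ and $\delta'\in\Delta'$ put
\begin{gather*}
h(y,\om)=(y\,\theta_\om(h)^{-1},\om),\qquad \delta(y,\om)=(y,\delta\om),\\
h'\delta'(y,\om)=(h'\delta'y\delta'^{-1},\delta'\om).
\end{gather*}
Since $\theta$ is equivariant, these formulas define commuting actions of $G$ and $G'$. If $X$ is a fundamental domain for $\Delta$ (resp.\ $\Delta'$), then $\{1\}\times X$ is one for $G$ (resp.\ $G'$). An invariant set has the form $K'\times Z$ with $Z$ invariant, so $\Om$ is ergodic. The last assertion is read off from the three formulas.
\end{proof}

\section{Rigid subgroups of $G$}\label{sec:rigid}

In this section we attach a group to a graph and recover the graph from any coupling. Let $\La\in\mathcal C$ and $\Delta=\Sigma\times\La$. Let $\Delta$ act on a nonempty countable simple graph $\mathcal G=(V,E)$, whose edges we view as two-element subsets of $V$. We assume that $\Sigma$ acts freely on $V$ and that every vertex lies on at least two edges. Put
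\[
D=Q^{(V)},\qquad I=\bigsqcup_{e\in E}D/Q^e,\qquad A=\Z^{(I)}=\bigoplus_{e\in E}A_e,\qquad K=A\rtimes D,
\]
where $A_e=\Z^{(D/Q^e)}$. The group $K$ depends functorially on $\mathcal G$, with respect to isomorphisms. So we can form the torsion-free group
\[
G=K\rtimes\Delta=\Z\wr_I(Q\wr_V\Delta).
\]
It acts on $\mathcal G$ through $\Delta$. It is finitely generated if $\Delta$ is finitely generated and has finitely many orbits on $V$ and on $E$. Primes will refer to a second set of such data, with the same $Q$ and $\Sigma$.

\begin{thm}\label{graphrigid}
Let $\Om$ be a coupling of $G$ and $G'$.
\begin{enumerate}
\item There is a $\Delta\times\Delta'$-invariant subset $\Om_0\subset\Om$ which is a coupling of $\Delta$ and $\Delta'$ with the same index as $\Om$.
\item There is a $G\times G'$-equivariant map $\kappa:\Om\to\Iso(\mathcal G,\mathcal G')$.
\end{enumerate}
\end{thm}

We prepare the proof with three lemmas. For $h\in K$, $a\in A$ and a finite set $F\subset V$, write $\Sigma_h=h\Sigma h^{-1}$ and $Q^F_a=aQ^Fa^{-1}$. These groups have property (T), and they form a countable conjugation invariant family $\cT$.

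For $b\in A$ let the \emph{type} $\tp(b)\subset V$ be the intersection of the edges $e$ with $b_e\neq0$, and put $\tp(0)=V$. Thus $\tp(b)$ is the edge $e$ exactly when $b\in A_e\setminus\{0\}$. Every singleton is also a type, since every vertex lies on two edges.

\begin{lem}\label{algebra}
\begin{enumerate}
\item $Q_a^F\cap Q_{a_1}^{F_1}=Q_a^{F_2}=Q_{a_1}^{F_2}$, where $F_2=F\cap F_1\cap\tp(a-a_1)$.
\item $\Sigma_h$ has trivial intersection with every $Q_a^F$ and with every $\Sigma_{h_1}$, $h_1\ne h$.
\item Every $G$-valued cocycle over a p.m.p.\ action of a property {\rm(T)} group reduces to $\cT$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $d,d_1\in D$ we have $ada^{-1}=a_1d_1a_1^{-1}$ if and only if $d=d_1$ and $d$ fixes $a-a_1$. Since $D/Q^e$ is a torsion-free group, $d$ fixes a given nonzero element of $A_e$ if and only if $d\in Q^e$.

(2) We have $Q_a^F\subset K$ and $\Sigma_h\cap K=\{1\}$. The torsion-free group $\Sigma$ acts freely on $V$, hence on $E$ and on $I$. So no nontrivial element of $\Sigma$ commutes with a nontrivial element of $K$. If $hsh^{-1}=h_1s_1h_1^{-1}\ne1$ with $s,s_1\in\Sigma$, then $s=s_1$ commutes with $h_1^{-1}h$, and therefore $h=h_1$.

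(3) By Theorem \ref{locate}(2) the cocycle reduces to $Q\wr_V\Delta$. By part (1) of that theorem it then reduces to $Q\wr_V\Sigma$, and by part (3) it reduces to $\cT$.
\end{proof}

Discard an invariant null set so that Lemma \ref{calculus} holds everywhere, for all members of $\cT$ and $\cT'$. Fix $\om$ and write $\prec$ for $\prec_\om$. By Lemmas \ref{algebra}(3) and \ref{calculus}(5), every $T\in\cT$ satisfies $T\prec T'$ for some $T'\in\cT'$, and conversely. It follows that
\begin{equation}\label{nobound}
\text{for $a\in A$, no $T'\in\cT'$ satisfies $Q_a^F\prec T'$ for all finite $F\subset V$.}
\end{equation}
Indeed, choose $T\in\cT$ with $T'\prec T$. By Lemma \ref{calculus}(4), $T$ would contain a finite index subgroup of every $Q_a^F$. As $V$ is infinite, this contradicts Lemma \ref{algebra}.

\begin{lem}\label{sigma}
Every $Q_a^F$ satisfies $Q_a^F\prec Q_{a'}^{F'}$ for some $a'$ and $F'$. The relation $\Sigma_h\prec\Sigma_{h'}$ is the graph of a bijection $K\to K'$.
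\end{lem}

\begin{proof}
Suppose that $Q_a^F\prec\Sigma_{h'}$ with $F\neq\emptyset$. For a finite set $F_1\supset F$ choose $T'\in\cT'$ with $Q_a^{F_1}\prec T'$. Then $Q_a^F\prec T'\cap\Sigma_{h'}$, so this intersection is nontrivial, and $T'=\Sigma_{h'}$. This contradicts \eqref{nobound}. The first assertion follows, and so does its analogue for $G'$.

If $\Sigma_h\prec Q_{a'}^{F'}$, this analogue and Lemma \ref{calculus}(4) put a finite index subgroup of $\Sigma_h$ inside $K$, which is false. Hence $\Sigma_h\prec\Sigma_{h'}$ for some $h'$. It is unique by Lemmas \ref{calculus}(3),(4) and \ref{algebra}(2). In the same way we get a map $K'\to K$. The two maps are inverse to each other by Lemma \ref{calculus}(4).
\end{proof}

\begin{lem}\label{beta}
For every $a\in A$ there is a unique $\beta(a)\in A'$ such that every $Q_a^F$ satisfies $Q_a^F\prec Q_{\beta(a)}^{F'}$ for some finite $F'$. The map $\beta$ is bijective, and its inverse is the map defined in the same way from $G'$ to $G$.
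\end{lem}

\begin{proof}
Call $Q_{a'}^{F'}$ \emph{small} if $|F'|\le2$. The small groups are closed under intersections, and a chain of small groups has at most three members. Suppose that every $Q_a^F$ satisfies $Q_a^F\prec T'$ for a small $T'$. By Lemma \ref{calculus}(3) there is a least such group $T'_F$. It increases with $F$, so there is a largest one among the $T'_F$. This contradicts \eqref{nobound}.

So we can fix $F_0$ such that $Q_a^{F_0}\prec T'$ holds for no small $T'$. If $a'\neq a''$, then $Q_{a'}^{F'}\cap Q_{a''}^{F''}$ is small. Hence there is exactly one $a'$ such that $Q_a^{F_0}\prec Q_{a'}^{F'}$ for some $F'$. By Lemma \ref{sigma} this $a'$ works for all $F\supset F_0$, and so for all $F$. We put $\beta(a)=a'$.

Let $\beta'$ be the map in the other direction. For each $F$ we have $Q_a^F\prec Q_{\beta(a)}^{F'}\prec Q_{\beta'\beta(a)}^{F''}$ for suitable $F',F''$. Lemmas \ref{calculus}(4) and \ref{algebra}(1) give $F\subset\tp(a-\beta'\beta(a))$. Thus $\beta'\beta(a)=a$, and by symmetry $\beta\beta'$ is the identity too.
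\end{proof}

\begin{proof}[Proof of Theorem \ref{graphrigid}]
(1) Let $\Om_0$ be the set of $\om$ for which the bijection of Lemma \ref{sigma} sends $1$ to $1$. It is $\Delta\times\Delta'$-invariant, because $\Delta$ and $\Delta'$ normalize $\Sigma$. Lemmas \ref{calculus}(2) and \ref{sigma} give
\[
\Om=\bigsqcup_{h\in K}h\Om_0=\bigsqcup_{h'\in K'}h'\Om_0 .
\]
Hence $m(\Om_0/\Delta)=m(\Om/G)$ and $m(\Om_0/\Delta')=m(\Om/G')$.

(2) Fix $\om$ and $a\in A$. For finite sets $F\subset V$ and $F'\subset V'$, write $F\sim F'$ if $Q_a^F\prec Q_{\beta(a)}^{F'}\prec Q_a^F$. By Lemma \ref{calculus}(4), if $F\sim F'$ and $F_1\sim F_1'$, then $F\subset F_1$ if and only if $F'\subset F_1'$. Also $F$ is empty if and only if $F'$ is.

Let $b\neq0$, $F=\tp(b)$ and $F'=\tp(\beta(a+b)-\beta(a))$. Since $Q_a^F=Q_{a+b}^F$, Lemmas \ref{beta}, \ref{calculus}(3) and \ref{algebra}(1) give $Q_a^F\prec Q_{\beta(a)}^{F'}$. The same argument applies to $\beta^{-1}$, so $F\sim F'$. The nonempty types of nonzero elements are exactly the singletons and the edges. Thus $\sim$ induces an inclusion preserving bijection between these sets for $\mathcal G$ and for $\mathcal G'$. In other words, there is a graph isomorphism $\kappa_a$ with
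\begin{equation}\label{types}
\tp\big(\beta(a+b)-\beta(a)\big)=\kappa_a(\tp(b))\qquad\text{for all }b\in A.
\end{equation}

We claim that $\kappa_a$ does not depend on $a$. Take distinct edges $e,f$ and nonzero elements $b\in A_e$, $c\in A_f$. Applying \eqref{types} to $(a,b)$ and to $(a+b,-b)$ gives $\kappa_{a+b}(e)=\kappa_a(e)$. Now consider
\begin{align*}
\beta(a+b)-\beta(a+c)&=[\beta(a+b)-\beta(a)]-[\beta(a+c)-\beta(a)]\\
&=[\beta(a+b+c)-\beta(a+c)]-[\beta(a+b+c)-\beta(a+b)].
\end{align*}
By the first line, this element of $A'$ has exactly two nonzero components, at the edges $\kappa_a(e)$ and $\kappa_a(f)$. By the second line, these two edges are $\kappa_{a+c}(e)$ and $\kappa_{a+b}(f)$. Since $\kappa_{a+b}(f)\ne\kappa_{a+b}(e)=\kappa_a(e)$, we get $\kappa_{a+b}(f)=\kappa_a(f)$. So $\kappa_{a+b}$ and $\kappa_a$ agree on all edges, and hence on all vertices. The groups $A_e$ generate $A$, and the claim follows.

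Let $\kappa_\om$ be the common value of the $\kappa_a$. It is determined by countably many relations $T\prec_\om T'$, so it is measurable in $\om$. An element $g\in G$ with image $\delta\in\Delta$ conjugates $Q_a^F$ to $Q_{g\cdot a}^{\delta F}$, where $g\cdot a$ is the action of $G$ on $A=G/(Q\wr_V\Delta)$. Equivariance therefore follows from Lemma \ref{calculus}(2).
\end{proof}

\section{ME-rigidity results}\label{sec:ME}

We now restate Theorem \ref{graphrigid} in a form that is easier to apply. A \emph{structure} is a nonempty countable set with a countable indexed family of finitary relations. Two structures that we compare are assumed to have the same signature. A structure is \emph{connected} if any two elements are joined by a finite chain in which consecutive elements occur together in a tuple of some relation. An action on a structure is \emph{cofinite} if there are finitely many relations, and finitely many orbits on the set and on each relation.

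\begin{thm}\label{rigidity}
To every action of a group $\La\in\mathcal C$ on a connected structure $\bA$ one can associate a torsion-free group $G=G(\La,\bA)$ which has $\La$ as a retract, and so acts on $\bA$. It is finitely generated if $\La$ is finitely generated and the action is cofinite. For two such groups $G,G'$ the following hold.
\begin{enumerate}
\item Every coupling $\Om$ of $G$ and $G'$ has a $G\times G'$-equivariant map to $\Iso(\bA,\bA')$. Moreover, $\Om$ contains a $\La\times\La'$-invariant subset which is a coupling of $\La$ and $\La'$ with the same index.
\item If $\La$ and $\La'$ have an ergodic coupling with an equivariant map to $\Iso(\bA,\bA')$, then $G$ and $G'$ have an ergodic coupling with the same index.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\hat\bA$ be the following structure on $\Sigma\times\bA$. Each relation of $\bA$ is copied to all the sets $\{s\}\times\bA$. For each $s_0$ in a fixed finite generating set of $\Sigma$ we add the relation $\{((s,x),(ss_0,x))\}$. An isomorphism $\hat\bA\to\hat\bA'$ commutes with right multiplication by $\Sigma$, and by connectedness it maps $\{1\}\times\bA$ onto some $\{s\}\times\bA'$. Hence $\Iso(\hat\bA,\hat\bA')=\Sigma\times\Iso(\bA,\bA')$.

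Next we code $\hat\bA$ by a graph, in a standard way. Start with the elements of $\hat\bA$ as vertices, all of one color. For each relation $R$ and each tuple $\bar x=(x_1,\dots,x_r)\in R$, add vertices $(R,\bar x,j)$ of color $(R,j)$, for $0\le j\le r$. For $j\ge1$ join $(R,\bar x,j)$ to $(R,\bar x,0)$ and to $x_j$. This colored graph is bipartite and has no isolated vertex. Number the colors by distinct integers $n\geq3$, in a way that depends only on the signature. To each vertex $v$ of color $n$ attach new vertices $(v,1),\dots,(v,n-1)$, which form a complete graph together with $v$. Let $\mathcal G$ be the resulting uncolored graph.

The group $\Delta=\Sigma\times\La$ acts on $\mathcal G$, and the assumptions of Section \ref{sec:rigid} hold. We let $G(\La,\bA)$ be the group defined there. If the action on $\bA$ is cofinite, then $\Delta$ has finitely many orbits of vertices and of edges.

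The edges of the colored graph are the edges of $\mathcal G$ that lie in no triangle, and the colors can be read from the attached complete graphs. So extension and restriction give $\Delta\times\Delta'$-equivariant Borel maps
\[
\Sigma\times\Iso(\bA,\bA')\longrightarrow\Iso(\mathcal G,\mathcal G')\longrightarrow\Sigma\times\Iso(\bA,\bA').
\]

(1) Theorem \ref{graphrigid} gives a subset $\Om_0$ and an equivariant map $(\rho,\kappa):\Om\to\Sigma\times\Iso(\bA,\bA')$. The set $\Om_0\cap\rho^{-1}(1)$ is $\La\times\La'$-invariant, and its translates under either copy of $\Sigma$ partition $\Om_0$. It is therefore a coupling of $\La$ and $\La'$ with the same index.

(2) If $\Om_1$ is the given coupling, then $\Sigma\times\Om_1$ is an ergodic coupling of $\Delta$ and $\Delta'$ with the same index. It maps equivariantly to $\Iso(\mathcal G,\mathcal G')$, and hence to $\Iso(K,K')$. Apply Lemma \ref{extend}.
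\end{proof}

\section{Linear equations over measure preserving actions}\label{sec:lin}

If $\F\car(X,\mu)$ is a p.m.p.\ action, the group ring $\Z[\F]$ acts on measurable functions $\varphi:X\to\Z$ by $(g\varphi)(x)=\varphi(g^{-1}x)$. Fix elements $p$, $u_m$, $g_{m,n}$, $h_{m,n}$ ($m,n\in\N$) which freely generate a subgroup $\F_\infty<\F$.

\begin{thm}\label{linear}
For every analytic subgroup $\cA<\Z^\N$ there are sequences $(f_n)$ and $(r_n)$ in $\Z[\F]$ such that the following are equivalent for $k\in\Z^\N$.
\begin{enumerate}
\item $k\in\cA$.
\item There are a p.m.p.\ action $\F\car X$ and a function $\varphi:X\to\Z$ such that $f_n\varphi=k_n$ and $r_n\varphi=0$ almost everywhere, for all $n$.
\item Condition {\rm(2)} holds with an ergodic action and with $\varphi=(p-1)\psi$ for some $\psi:X\to\Z$.
\end{enumerate}
\end{thm}

The first lemma is an identity for the St.\ Petersburg distribution. The phenomenon behind it is known. The mean of a sum of three non-integrable random variables need not be determined by their distributions \cite{Si77}, and the constants which such a sum can be equal to form a bounded set \cite{PRWW}.

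\begin{lem}\label{petersburg}
For every $N\geq1$ there are a standard probability space $Y$ and a function $b:Y\to\Z$ with the following property. For each integer $|q|\le N$ there are measure preserving automorphisms $S,T$ of $Y$ with $b\circ S+b\circ T-2b=q$.
\end{lem}

\begin{proof}
Let $Y_0=[0,1]\times\{0,1\}$ with the uniform measure. Let $b_0$ be a function of the first coordinate which takes the value $2^j$ with probability $2^{-j-1}$, for $j\ge0$. Put $(b_1,b_2)=(2b_0,1)$ where the second coordinate is $0$, and $(b_1,b_2)=(1,2b_0)$ elsewhere. Then $b_1+b_2-2b_0=1$. The three functions have the same distribution, so $b_1=b_0\circ S_0$ and $b_2=b_0\circ T_0$ for measure preserving automorphisms $S_0,T_0$.

Take $Y=Y_0^{2N}$ and $b(y)=\sum_{i\le N}b_0(y_i)-\sum_{i>N}b_0(y_i)$. Let $S,T$ act as $S_0,T_0$ on $|q|$ of the coordinates and trivially on the others. These coordinates are chosen in the first half if $q\geq0$, and in the second half if $q<0$.
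\end{proof}

We can store countably many such functions in a single one by giving them small supports. Put
\[
e_{m,n}=(g_{m,n}+h_{m,n}-2)(1+u_m+\dots+u_m^{2^m-1})\in\Z[\F_\infty].
\]

\begin{lem}\label{rows}
Let $q_{m,n}$ be integers. The system $e_{m,n}\varphi=q_{m,n}$ $(m,n\in\N)$ has a solution $\varphi:X\to\Z$ over some p.m.p.\ action of $\F$ if and only if $\sup_n|q_{m,n}|<\infty$ for every $m$. In that case it has a solution of the form $\varphi=(p-1)\psi$ over an ergodic action.
\end{lem}

\begin{proof}
Let $\varphi$ be a solution and fix $m$. The $\ell^1$-norm of $e_{m,n}$ is at most $M=2^{m+2}$. Choose $R$ with $\mu(|\varphi|>R)<1/M$. With positive probability, all the translates of $\varphi$ that occur in $e_{m,n}\varphi$ have modulus at most $R$. Hence $|q_{m,n}|\le MR$ for all $n$.

Conversely, take $Y_m$ and $b_m$ from Lemma \ref{petersburg} with $N\geq\sup_n|q_{m,n}|$, and put $X_m=Y_m\times\Z/2^m\Z$. Let $u_m$ add $1$ to the second coordinate. Let $g_{m,n}$ and $h_{m,n}$ act on the first coordinate so that $(g_{m,n}+h_{m,n}-2)b_m=q_{m,n}$. The function $\varphi_m(y,i)=b_m(y)1_{\{i=0\}}$ satisfies $e_{m,n}\varphi_m=q_{m,n}$, and its support has measure at most $2^{-m}$.

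On $X=\prod_mX_m$ let the generators with first index $m$ act on the $m$-th coordinate only. By the Borel--Cantelli lemma, $\Phi(x)=\sum_m\varphi_m(x_m)$ is almost surely a finite sum. The coefficients of $e_{m,n}$ add up to zero, so $e_{m,n}$ annihilates functions that do not depend on $x_m$. Thus $e_{m,n}\Phi=q_{m,n}$.

Now let these generators act on the first coordinate of $X\times X$, and let $p$ act by the flip. If $\psi(x,x')=\Phi(x')$, then $(p-1)\psi(x,x')=\Phi(x)-\Phi(x')$ is again a solution. This action of $\F_\infty$ is a factor of the restriction to $\F_\infty$ of the co-induced action of $\F$. We pull $\psi$ back to the co-induced action and pass to an ergodic component.
\end{proof}

Finally, we describe analytic subgroups by boundedness conditions.

\begin{lem}\label{normalform}
Let $\cA<\Z^\N$ be an analytic subgroup. There are a countable abelian group $U$, subsets $U_m$ $(m\in\N)$ with union $U$, and elements $y_n\in U$, such that $\cA$ is the set of sequences $(q(y_n))_n$, where $q:U\to\Z$ runs over the homomorphisms that are bounded on every $U_m$.
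\end{lem}

\begin{proof}
Choose a closed set $Z\subset\Z^\N$ whose projection to the even coordinates is $\cA$. Let $x_n:Z\to\Z$ be the coordinate functions and put $y_n=x_{2n}$. Let $U$ be the unital ring of functions on $Z$ generated by the $x_n$ and the $1_{\{x_n=j\}}$. Let $(U_m)$ enumerate the following sets: the singletons, the set of all idempotents, and the sets
\begin{equation}\label{tails}
\{j\,u\,1_{\{|x_n|>j\}}\mid j\ge1\},\qquad u\in U,\ n\in\N .
\end{equation}
Evaluation at a point of $Z$ is bounded on each of them. So every element of $\cA$ has the required form. As $\cA$ is a group, it remains to show that an additive map $q:U\to\Z$ which is bounded on each $U_m$ is a finite integer combination of evaluations.

For $w\in\Z^n$ let $1_w\in U$ be the indicator of the set of points of $Z$ that begin with $w$, and put $q_n(w)=q(1_w)$. Boundedness on the idempotents gives $\sup_n\|q_n\|_1<\infty$. In particular $q_n$ has finite support. Boundedness on \eqref{tails} gives $q(u)=q(u1_{\{|x_n|\le j\}})$ for all large $j$.

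Suppose that $u\in U$ depends only on the first $n$ coordinates. Truncating them one after the other, we can multiply $u$ by the indicator of a finite box containing the support of $q_n$, without changing $q(u)$. Hence
\begin{equation}\label{integral}
q(u)=\sum_{w\in\operatorname{supp}q_n}u(w)\,q_n(w).
\end{equation}
It follows that $q_n$ is the push-forward of $q_{n+1}$. The integers $\|q_n\|_1$ are therefore nondecreasing, and so they are constant from some $n_0$ on. From then on there is no cancellation: the positive and negative parts of $q_{n+1}$ push forward to those of $q_n$. We can thus follow each unit of mass of $q_{n_0}$ along an infinite branch, and these branches belong to $Z$ because $Z$ is closed. By \eqref{integral}, $q$ is the corresponding signed sum of evaluations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Write $U_m=\{v_{m,n}\mid n\in\N\}$, allowing repetitions. For each $j$ choose $(m,n)$ with $v_{m,n}=y_j$ and put $f_j=e_{m,n}$. Let $(r_j)$ enumerate the elements $(g-1)e_{m,n}$, $g\in\F$, together with the finite integer combinations $\sum c_{m,n}e_{m,n}$ for which $\sum c_{m,n}v_{m,n}=0$.

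If $k\in\cA$, take $q$ as in Lemma \ref{normalform} with $q(y_j)=k_j$. Lemma \ref{rows}, applied to $q_{m,n}=q(v_{m,n})$, gives (3). Clearly (3) implies (2).

Assume (2). After passing to an ergodic component, the invariant functions $e_{m,n}\varphi$ are constants $q_{m,n}$. The remaining equations $r_j\varphi=0$ say that $q(v_{m,n})=q_{m,n}$ is a well defined homomorphism on $U$. It is bounded on each $U_m$ by Lemma \ref{rows}, and $q(y_j)=k_j$. Hence $k\in\cA$.
\end{proof}

In both applications the unknown function is carried by the following structure $\mathbb D$. Its underlying set is $\F\sqcup(\F\times\Z)$. Here and below, the parts of a disjoint union are marked by unary relations. The other relations of $\mathbb D$ are $\{(g,gs)\}$ for each of the two generators $s$ of $\F$, the projection $\{((g,j),g)\}$, and the successor $\{((g,j),(g,j+1))\}$. The automorphisms of $\mathbb D$ are exactly the maps
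\[
\phi_{h,B}:\quad g\mapsto hg,\qquad(g,j)\mapsto(hg,j+B(g)),
\]
with $h\in\F$ and $B:\F\to\Z$. We extend $B$ linearly to $\Z[\F]$. The group $\F$ acts by the maps $\phi_{g,0}$, and
\begin{equation}\label{shift}
\phi_{g',0}\,\phi_{h,B}\,\phi_{g,0}=\phi_{g'hg,\,B(g\,\cdot\,)} .
\end{equation}

Given an ergodic p.m.p.\ action $\F\car X$ and $\psi:X\to\Z$, put $B_x(g)=(g\psi)(x)$. The formula $(g,g')(h,x)=(g'hg^{-1},gx)$ makes $\F\times X$ an ergodic self-coupling of $\F$ of index one. By \eqref{shift}, the map
\begin{equation}\label{basic}
\F\times X\to\Aut(\mathbb D),\qquad(h,x)\mapsto\phi_{h,B_x}
\end{equation}
is equivariant.

\section{ME-complexity results}\label{sec:complexity}

We first realize the coset relations of dense analytic subgroups of $\Z^\N$, and then deduce Theorem \ref{mainA}.

\begin{thm}\label{cosets}
There is an integer $d$ such that for every dense analytic subgroup $\cA<\Z^\N$ there is a Borel family $(G_k)_{k\in\Z^\N}$ of torsion-free marked groups on $d$ generators with
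\[
k-k'\in\cA\iff G_k\cong_{ME}G_{k'}\iff G_k\cong_{OE}G_{k'} .
\]
\end{thm}

\begin{proof}
\emph{The groups.} Let $M=\Z[\F]\oplus\Z$, with $\F$ acting by $g(f,j)=(gf,j)$. For $B:\F\to\Z$ define an automorphism of the abelian group $M$ by $\theta_B(f,j)=(f,j+B(f))$. Let $\tau=\theta_1$ correspond to the constant function $1$. It commutes with $\F$ and with every $\theta_B$. The group
\[
\La=M\rtimes(\F\times\langle\tau\rangle)
\]
is finitely generated and belongs to $\mathcal C$.

Take $f_n,r_n$ from Theorem \ref{linear}, and put $\tilde f_n=f_n(p-1)$ and $\tilde r_n=r_n(p-1)$. Let $N_k<M$ be the subgroup generated by
\[
(g\tilde f_n,-k_n),\qquad(g\tilde r_n,0),\qquad g\in\F,\ n\in\N .
\]
It is $\F$-invariant and is fixed pointwise by $\tau$. We claim that
\begin{equation}\label{infiniteorder}
N_k\cap(0\oplus\Z)=0 .
\end{equation}
An element of $N_k$ involves only finitely many of the $k_n$, so by density we may assume that $k\in\cA$. Take $\psi$ from Theorem \ref{linear}(3). For almost every $x$ the homomorphism $(f,j)\mapsto(f\psi)(x)+j$ vanishes on $N_k$, and this proves \eqref{infiniteorder}.

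View the part $\F\times\Z$ of $\mathbb D$ as a subset of $M$. It generates $M$. Let $\bA_k$ be the structure $\mathbb D\sqcup M/N_k$ with the additional relation
\[
\{(y,v,y+v)\mid y\in M/N_k,\ v\in\F\times\Z\}.
\]
Let $\La$ act on $M/N_k$ by affine maps. On $\mathbb D$ let $M$ act trivially, $\F$ as before, and $\tau$ by $\phi_{1,1}$. The structure $\bA_k$ is connected, and $\La$ is transitive on each of its finitely many relations. Put $G_k=G(\La,\bA_k)$.

The graph of $\bA_k$ is a quotient of the fixed graph obtained by using $M$ in place of $M/N_k$. Choose representatives for the orbits of vertices and of edges in this fixed graph. Mark $G_k$ by generators of $\Sigma\times\La$, generators of $Q$ at the chosen vertices, and a generator of $\Z$ at the trivial coset over each chosen edge. The number of generators depends neither on $k$ nor on $\cA$. Whether a given word is trivial in $G_k$ is decided by finitely many equalities between vertices, hence by finitely many conditions of the form $v\in N_k$. These conditions are Borel in $k$. So $k\mapsto G_k$ is Borel.

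\vskip 0.05in
\emph{Measure equivalence implies $k-k'\in\cA$.} Let $\phi\in\Iso(\bA_k,\bA_{k'})$ restrict to $\phi_{h,B}$ on $\mathbb D$. We claim that
\begin{equation}\label{constraint}
B(\tilde f_n)=k_n-k_n',\qquad B(\tilde r_n)=0\qquad\text{for all }n.
\end{equation}
Composing with $h^{-1}\in\La$, we may assume that $h=1$. Then $\phi(y+v)=\phi(y)+\theta_B(v)$ for all $y\in M/N_k$ and $v\in\F\times\Z$, and hence for all $v\in M$. Thus $\theta_B(N_k)\subset N_{k'}$. So $N_{k'}$ contains $(\tilde f_n,B(\tilde f_n)-k_n)$ and $(\tilde r_n,B(\tilde r_n))$. Now \eqref{constraint} follows from \eqref{infiniteorder} for $k'$.

Let $\Om$ be a coupling of $G_k$ and $G_{k'}$. Theorem \ref{rigidity} gives an equivariant map $\Om\to\Iso(\bA_k,\bA_{k'})$, and so a function $B_\om$ for each $\om$. The action of $G_{k'}$ changes $B_\om$ only by additive constants. Therefore $\varphi(\om)=B_\om(p-1)$ is a function on the finite measure space $\Om/G_{k'}$, on which $\F<G_k$ acts. By \eqref{shift}, $(f\varphi)(\om)=B_\om(f(p-1))$ for all $f\in\Z[\F]$. So \eqref{constraint} says that $f_n\varphi=k_n-k_n'$ and $r_n\varphi=0$. By Theorem \ref{linear}, $k-k'\in\cA$.

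\vskip 0.05in
\emph{The condition $k-k'\in\cA$ implies orbit equivalence.} Take $X$ and $\psi$ from Theorem \ref{linear}(3) for $k-k'$, and put $B_x(g)=(g\psi)(x)$. Then $B_x(g\tilde f_n)=k_n-k_n'$ and $B_x(g\tilde r_n)=0$ for all $g$ and $n$. Hence $\theta_{B_x}$ maps the generators of $N_k$ to those of $N_{k'}$. Also $\theta_{B_{gx}}=g\theta_{B_x}g^{-1}$.

Write $\La=L\rtimes\F$, where $L=M\rtimes\langle\tau\rangle$. For $(h,x)\in\F\times X$, the automorphism $h\theta_{B_x}$ of $M$ extends to an automorphism of $L$ that fixes $\tau$. It also induces a bijection $M/N_k\to M/N_{k'}$, which together with \eqref{basic} is an isomorphism $\bA_k\to\bA_{k'}$. These two maps on $\F\times X$ satisfy the assumptions of Lemma \ref{extend}. We obtain an ergodic self-coupling of $\La$ of index one with an equivariant map to $\Iso(\bA_k,\bA_{k'})$. By Theorem \ref{rigidity}(2), $G_k\cong_{OE}G_{k'}$. This in turn implies $G_k\cong_{ME}G_{k'}$.
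\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
We may assume that $\mathcal E$ is defined on $\{0,1\}^\N$. Identify $\N$ with the set of finite binary words. Let $k(x)\in\Z^\N$ be the indicator of the set of initial segments of $x$. These sets are infinite and almost disjoint, so the $k(x)$ are linearly independent modulo $\Z^{(\N)}$.

Let $\cA$ be the group generated by $\Z^{(\N)}$ and the differences $k(x)-k(y)$ with $x\,\mathcal E\,y$. It is dense and analytic. When an element of $\cA$ is written, modulo $\Z^{(\N)}$, as a combination of the $k(x)$, the coefficients add up to zero on every $\mathcal E$-class. Hence $k(x)-k(y)\in\cA$ if and only if $x\,\mathcal E\,y$. Put $G_x=G_{k(x)}$.

It remains to recall why the two relations are analytic. Finite groups form a countable set and can be ignored. A coupling of infinite groups can be made nonatomic, keeping its index and its ergodicity, by taking the product with a Bernoulli action of $G\times G'$. It can then be realized on $\R$ with Lebesgue measure. The tuples formed by two marked groups, their commuting actions on $\R$ and two fundamental domains of finite measure make up a standard Borel space. On this space the index is a Borel function and ergodicity is a Borel condition. Both relations are thus projections of Borel sets.
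\end{proof}

\begin{cor}
There is a finitely generated group whose measure equivalence class is not Borel. Measure equivalence of finitely generated groups does not reduce to the orbit equivalence relation of any Borel action of a Polish group. In particular, one cannot assign to these groups, in a Borel way, von Neumann algebras with separable predual whose isomorphism class is a complete invariant for measure equivalence.
\end{cor}

\begin{proof}
For the first assertion, apply Theorem \ref{mainA} to a relation with a non-Borel class. For the second, apply it to the relation $E_1$ of eventual equality on $\R^\N$, which reduces to no such orbit equivalence relation \cite{KL97}. Finally, two von Neumann algebras on a separable Hilbert space are isomorphic if and only if their infinite multiples are unitarily conjugate.
\end{proof}

\section{Index results}\label{sec:index}

We begin with the easy half of Theorem \ref{mainB}.

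\begin{lem}\label{necessary}
For every countable group $G$, the set $I_{ME}(G)$ is an analytic subgroup of $\R_+^*$.
\end{lem}

\begin{proof}
We may assume that $G$ is infinite. The set is analytic by the end of the proof of Theorem \ref{mainA}. It contains $1$ and is closed under inverses. Write $\mathcal R_X$ for the orbit equivalence relation of a free ergodic p.m.p.\ action $G\car X$. Then $t\in I_{ME}(G)$ if and only if some amplification $\mathcal R_X^t$ is again of the form $\mathcal R_Y$.

This property passes from $X$ to any ergodic extension $Z$. Indeed, $\mathcal R_Z^t$ is then a class-bijective extension of $\mathcal R_Y$, and the action $G\car Y$ lifts to it. Given $s,t\in I_{ME}(G)$, let $Z$ be an ergodic joining of actions that witness $s$ and $t$. Both $\mathcal R_Z^s$ and $\mathcal R_Z^t$ come from free actions of $G$, so $t/s\in I_{ME}(G)$.
\end{proof}

For the other half we need a structure whose automorphisms determine the index. Let $S$ be a countable set and let $a_s$, $s\in S$, be positive integers. Put $W=\Z^{(S)}$, and let $\La_0=\bigoplus_sa_s\Z$ act on $W$ by translations. For a permutation $\sigma$ of $S$, let $\mathcal P_\sigma$ be the set of permutations $T$ of $W$ such that
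\[
w_s=w_s'\iff(Tw)_{\sigma s}=(Tw')_{\sigma s}\qquad\text{for all }w,w'\in W,\ s\in S .
\]
The group $\La_0\times\La_0$ acts on $\mathcal P_\sigma$ by $((\lambda,\lambda')T)(w)=T(w-\lambda)+\lambda'$.

\begin{lem}\label{hamming}
Assume that $\sum_s|\log(a_{\sigma s}/a_s)|<\infty$. Then $\La_0$ has an ergodic self-coupling with an equivariant map to $\mathcal P_\sigma$. Every self-coupling of $\La_0$ with such a map has index $\prod_sa_{\sigma s}/a_s$.
\end{lem}

\begin{proof}
Fix $s$ and write $a=a_s$, $a'=a_{\sigma s}$. Choose a permutation $T^0$ of $\Z$ which commutes with translation by $aa'$ and satisfies $T^0(-ja)=-ja'$ for $0\le j<\min(a,a')$. Let $\Om_s=\Z^2/\Z(a',a)$, where the generators of $a\Z$ and $a'\Z$ act by adding $(1,0)$ and $(0,1)$. The formula $T_{(i,j)}(w)=T^0(w-ia)+ja'$ defines an equivariant map from $\Om_s$ to the permutations of $\Z$. The sets
\[
D_s=\{(j,j)\mid0\le j<a\},\qquad D_s'=\{(j,j)\mid0\le j<a'\}
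\]
are fundamental domains for $a\Z$ and $a'\Z$. For $\om$ in $C_s=D_s\cap D_s'$ we have $T_\om(0)=0$. Normalize the counting measure on $\Om_s$ so that $C_s$ has measure one.

Let $\Om$ be the set of $\om\in\prod_s\Om_s$ with $\om_s\in C_s$ for all but finitely many $s$. Give it the measure which is the product measure on $\prod_{s\in F}\Om_s\times\prod_{s\notin F}C_s$ for every finite $F$. Let $(\lambda,\lambda')\in\La_0\times\La_0$ act on $\Om_s$ through $(\lambda_s,\lambda'_{\sigma s})$. The sets $\Om\cap\prod D_s$ and $\Om\cap\prod D_s'$ are fundamental domains, of finite measures $\prod\max(1,a_s/a_{\sigma s})$ and $\prod\max(1,a_{\sigma s}/a_s)$. The orbits are the tail classes, so the coupling is ergodic by Kolmogorov's zero--one law. The required map is given by $(T_\om w)_{\sigma s}=T_{\om_s}(w_s)$.

\vskip 0.05in
Now let $\Om$ be any self-coupling with an equivariant map $\om\mapsto T_\om\in\mathcal P_\sigma$. We write $\La_0'$ for the second copy of $\La_0$. After splitting $\Om$ into countably many invariant sets, we may assume that $\Om=(\La_0\times\La_0')C$, where $T_\om(0)$ has a constant value $w_0$ on $C$. For a finite set $F\subset S$ put
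\[
\La_F=\La_0\cap\Z^F,\qquad\La'_F=\La_0'\cap\Z^{\sigma F},\qquad\Om_F=(\La_F\times\La_F')C .
\]
For $\om\in\Om_F$ we have $T_\om(\Z^F)=w_0+\Z^{\sigma F}$. Hence the translates of $\Om_F$ by different cosets in $\La_0/\La_F$ are disjoint, and the same holds for $\La_0'/\La_F'$. It follows that, as $F\uparrow S$,
\begin{equation}\label{limits}
m(\Om_F/\La_F)\uparrow m(\Om/\La_0),\qquad m(\Om_F/\La_F')\uparrow m(\Om/\La_0').
\end{equation}

The group $\La_F\times\La_F'$ acts on $\{(\om,w,w')\mid\om\in\Om_F,\ w\in\Z^F,\ w'=T_\om w\}$, where $(\lambda,\lambda')$ translates $w$ by $\lambda$ and $w'$ by $\lambda'$. This action preserves the product of $m$ and counting measure. We get one fundamental domain by restricting $w$ to a transversal for $\La_F$ and $\om$ to a fundamental domain for $\La_F'$. We get another by restricting $w'$ to a transversal for $\La_F'$ and $\om$ to a fundamental domain for $\La_F$. Their measures are equal, that is,
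\[
m(\Om_F/\La_F')\prod_{s\in F}a_s=m(\Om_F/\La_F)\prod_{s\in F}a_{\sigma s}.
\]
Together with \eqref{limits}, this gives the index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
By Lemma \ref{necessary} we only have to realize a given analytic subgroup $\mathcal F<\R_+^*$. Put $t_n=1+2^{-n}$. On the Borel subgroup of those $k\in\Z^\N$ with $\sum|k_n|\log t_n<\infty$, consider the Borel homomorphism $\pi(k)=\prod t_n^{k_n}$. Since $\log t_n\to0$, the greedy algorithm shows that $\pi$ maps onto $\R_+^*$. So $\cA=\pi^{-1}(\mathcal F)$ is an analytic subgroup with $\pi(\cA)=\mathcal F$. Take $f_n,r_n$ from Theorem \ref{linear}.

Let $S=\N\times\Z$. Put $a_{(n,i)}=2^n$ for $i<0$ and $a_{(n,i)}=2^n+1$ for $i\geq0$. For the permutation $\sigma_k(n,i)=(n,i+k_n)$, with $k\in\cA$, we have
\[
\sum_s|\log(a_{\sigma_ks}/a_s)|=\sum_n|k_n|\log t_n,\qquad\prod_sa_{\sigma_ks}/a_s=\pi(k).
\]

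Let $\bA=\mathbb D\sqcup S\sqcup W$, with the relations of $\mathbb D$ and the following ones:
\begin{enumerate}
\item[(a)] for each $n$, the successor relation on $\{n\}\times\Z\subset S$;
\item[(b)] the relation $\{(w,w',s)\mid w_s=w_s'\}\subset W\times W\times S$;
\item[(c)] for each $n$, writing $f_n=\sum_{l=1}^Nc_lh_l$, the set of tuples
\[
\big((gh_1,j_1),\dots,(gh_N,j_N),(n,i)\big)\in(\F\times\Z)^N\times S
\]
with $g\in\F$ and $\sum c_lj_l=i$;
\item[(d)] for each $n$, writing $r_n=\sum_{l=1}^Nc_lh_l$, the set of tuples $((gh_l,j_l))_{l\le N}$ with $g\in\F$ and $\sum c_lj_l=0$;
\item[(e)] the full binary relation, which makes $\bA$ connected.
\end{enumerate}
The automorphisms of $\bA$ are exactly the triples $(\phi_{h,B},\sigma_k,T)$ with $k\in\Z^\N$, $T\in\mathcal P_{\sigma_k}$ and
\begin{equation}\label{link}
B(gf_n)=k_n,\qquad B(gr_n)=0\qquad\text{for all }g\in\F,\ n\in\N .
\end{equation}
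The group $\La=\F\times\La_0\in\mathcal C$ acts on $\bA$, with $\F$ acting on $\mathbb D$, with $\La_0$ acting on $W$, and with $S$ fixed pointwise. We show that $G=G(\La,\bA)$ satisfies $I_{ME}(G)=\mathcal F$.

Let $k\in\cA$, and take a solution $\varphi$ over an ergodic action $\F\car X$ from Theorem \ref{linear}. Then $B_x(g)=(g\varphi)(x)$ satisfies \eqref{link}. Form the product of the coupling in \eqref{basic} with the ergodic coupling given by Lemma \ref{hamming} for $\sigma_k$. This is an ergodic self-coupling of $\La$ of index $\pi(k)$ with an equivariant map to $\Aut(\bA)$. By Theorem \ref{rigidity}(2), $\pi(k)\in I_{ME}(G)$.

Conversely, let $\Om$ be an ergodic self-coupling of $G$ of index $t$. Theorem \ref{rigidity}(1) gives an equivariant map $\om\mapsto(\phi_{h_\om,B_\om},\sigma_{k_\om},T_\om)$ and a self-coupling $\Om_1\subset\Om$ of $\La$ of index $t$. As $G$ acts trivially on $S$, the sequence $k_\om$ is invariant, hence equal to a constant $k$. By \eqref{shift}, $\varphi(\om)=B_\om(1)$ is a function on the quotient of $\Om$ by the second copy of $G$, and $(f\varphi)(\om)=B_\om(f)$ for $f\in\Z[\F]$. So \eqref{link} and Theorem \ref{linear} give $k\in\cA$.

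The set $\Om_2=\{\om\in\Om_1\mid h_\om=1\}$ is $\La_0\times\La_0$-invariant, and its translates under either copy of $\F$ partition $\Om_1$. So it is a self-coupling of $\La_0$ of index $t$, and it maps equivariantly to $\mathcal P_{\sigma_k}$. By Lemma \ref{hamming}, $t=\pi(k)\in\mathcal F$.
\end{proof}

\begin{rem}
The groups in the last proof are not finitely generated. We do not know whether every analytic subgroup of $\R_+^*$ is the index group of a finitely generated group.
\end{rem}

\end{document}
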